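\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Sl}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cl}{\mathcal C}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Circ}{\mathrm{Circ}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\Sep}{\mathrm{Sep}}

\title{Cluster separation and scaling relations for percolation on slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kesten's scaling relations describe near-critical planar percolation in terms of critical arm probabilities. We prove them for Bernoulli bond percolation on the slabs $\Z^2\times\{0,\dots,k\}$, on both sides of the critical point. In particular, the correlation lengths at $p_c-t$ and $p_c+t$ are of the same order, and so are the mean sizes of finite clusters.

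The main step is an arm-separation theorem that uses neither interfaces nor leftmost crossings and holds under arbitrary conditioning away from the separation zone. Following an idea of Gassmann, Manolescu and Mohanarangan, we construct two explorations, at least one of which exposes the arms of any given configuration.
\end{abstract}

\maketitle

\section{Introduction}

Near its critical point, a percolation model should be governed by a single length $L(p)$. Below this length it should look critical, and above it finite clusters should be exponentially rare. Kesten \cite{Kes87} proved this for Bernoulli percolation on planar lattices and deduced the scaling relations; see \cite{Nol08} for an account, \cite{DMT21} for another approach and \cite{DM22} for planar FK-percolation. The theory rests on arm separation, whose proofs use leftmost crossings and interfaces.

Slabs are the simplest two-dimensional graphs on which these objects are unavailable. Duminil-Copin, Sidoravicius and Tassion \cite{DST16} proved that critical percolation on a slab has no infinite cluster. Newman, Tassion and Wu \cite{NTW17} established the box-crossing property, whose lower bound was also obtained in \cite{BS15}. They list Kesten's relations among the planar consequences of this property and expect such results to extend to slabs \cite[Section~3]{NTW17}. Since then, Basu and Sapozhnikov \cite{BS17} have proved quasi-multiplicativity of the one-arm event, and Castro, Sanchis and Silva \cite{CSS24} have bounded the correlation length above $p_c$ by a power of $1/(p-p_c)$. To our knowledge, neither quasi-multiplicativity of the pivotal event nor Kesten's near-critical relations were known on a slab. We prove both.

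Our starting point is the recent work of Gassmann, Manolescu and Mohanarangan \cite{GMM26}. They split planar arm separation into a geometric step, which \emph{exposes} the arms to tubes, and a probabilistic step, which glues them to crossings of these tubes. Their geometric step is an alternative valid for every configuration: either the exploration from the left succeeds, or the one from the right does. We find an alternative of this kind that survives without planarity. The choice between left and right becomes the choice of which of two clusters to explore first.

\subsection{Definitions and main result}

Fix $k\ge1$ and let $\PP_p$ be Bernoulli bond percolation on $\Sl=\Z^2\times\{0,\dots,k\}$, with critical point $p_c$. A \emph{column} is a set $\{z\}\times\{0,\dots,k\}$. Distances and diameters are measured with the supremum norm $|\cdot|$ of the projection to $\Z^2$. Set
\[
\La_r(z)=\{x\in\Sl:|x-z|\le r\},\quad \partial\La_r(z)=\{x:|x-z|=r\},\quad \Ann(r,s)=\{x:r\le|x|\le s\}.
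\]
We omit $z$ when it is $0$, and round radii down. Each edge $e$ has a distinguished endpoint, at which $\La_r(e)$ is centred. Write $E(D)$ for the set of edges with both endpoints in $D$, and $\Cl(X)$ for the set of vertices connected to $X$. We call $\Cl(X)$ the cluster of $X$, even if $X$ is not a single vertex.

Let $A_1(n)=\{0\lr\partial\La_n\}$ and $A_1(r,s)=\{\La_r\lr\partial\La_s\}$. Let $A_4(e,n)$ be the event that, in $\La_n(e)$ with $e$ removed, both endpoints of $e$ are connected to $\partial\La_n(e)$ but not to each other; $A_4(e,0)$ is the sure event. Let $A_4(r,s)$ be the event that the configuration in $\Ann(r,s)$ has two distinct clusters joining the two boundaries. In the plane, these would be the alternating four-arm events. Put
\[
\pi_1(p;n)=\PP_p[A_1(n)],\qquad \pi_4(p;n)=\max_e\PP_p[A_4(e,n)],\qquad \pi_j(p;r,s)=\PP_p[A_j(r,s)],
\]
and drop $p$ when $p=p_c$. Finally, set $\theta(p)=\PP_p[0\lr\infty]$, $\chi(p)=\EE_p[\#\Cl(0);\,0\nlr\infty]$ and
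\[
L_\eps(p)=\min\{n\ge1:\pi_1(p;n,2n)\notin[\eps,1-\eps]\}.
\]

\begin{thm}[Scaling relations]\label{thm:main}
There exists $\eps_0=\eps_0(k)>0$ such that the following holds for every $\eps\in(0,\eps_0]$. For $p\ne p_c$ close enough to $p_c$, with $L=L_\eps(p)$,
\begin{align}
\pi_j(p;n)&\asymp\pi_j(n)&&\text{for $j\in\{1,4\}$ and $n\le L$},\label{eq:stab}\\
|p-p_c|\,L^2\pi_4(L)&\asymp1,\label{eq:L}\\
\theta(p)&\asymp\pi_1(L)&&\text{if $p>p_c$},\label{eq:theta}\\
\chi(p)&\asymp L^2\pi_1(L)^2,\label{eq:chi}
\end{align}
and, for $n\ge L$,
\begin{equation}\label{eq:xi}
c\,\pi_1(L)e^{-Cn/L}\le\PP_p[0\lr\partial\La_n,\ 0\nlr\infty]\le C\,\pi_1(L)e^{-cn/L}.
\end{equation}
Moreover, $L_\eps(p_c-t)\asymp L_\eps(p_c+t)$ as $t\downarrow0$. All constants depend only on $k$ and $\eps$.
\end{thm}

\subsection{Comments and consequences}

\subsubsection*{Critical exponents}
We do not prove that critical exponents exist. If $\pi_j(n)=n^{-\xi_j+o(1)}$ for $j=1,4$, then Theorem~\ref{thm:main} shows that the exponents below exist too, and that
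\[
\nu=\nu'=\frac1{2-\xi_4},\qquad\beta=\xi_1\nu,\qquad\gamma=\gamma'=2(1-\xi_1)\nu.
\]

\subsubsection*{Symmetry without duality}
No duality exchanges the two phases of a slab. Nevertheless, Theorem~\ref{thm:main} gives, unconditionally,
\[
\chi(p_c-t)\asymp\chi(p_c+t)\asymp\theta(p_c+t)^2L_\eps(p_c-t)^2 .
\]

\subsubsection*{Inputs}
We use the FKG and BK inequalities, Russo's formula and Peierls' argument for finitely dependent fields \cite{Gri99,LSS97}. We import one result about slabs. Let $\Circ(r,s)$ be the event that $\La_s\setminus\La_r$ contains an open circuit surrounding $\La_r$, that is, one whose projection has non-zero winding number around $0$. By \cite[Corollary~3.2]{NTW17}, there exists $\kappa=\kappa(k)>0$ such that
\begin{equation}\tag{RSW}\label{eq:RSW}
\PP_{p_c}[\Circ(\ell,2\ell)]\ge2\kappa\quad\text{and}\quad\PP_{p_c}[\La_\ell\nlr\partial\La_{2\ell}]\ge2\kappa\qquad\text{for all }\ell\ge1 .
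\end{equation}
Throughout, $p$ lies in $I=[p_c/2,(1+p_c)/2]$. We call $p$ \emph{$n$-regular} if
\[
\PP_p[\Circ(\ell,5\ell)]\ge\kappa\quad\text{and}\quad\PP_p[\La_\ell\nlr\partial\La_{5\ell}]\ge\kappa\qquad\text{for all }1\le\ell\le n .
\]
Thus $p_c$ is $n$-regular for every $n$. Constants $c,C>0$ depend only on $k$ unless stated otherwise. Estimates at bounded scales follow by prescribing finitely many edges, and we use them without comment.

\subsection{Separated clusters in annuli}

Fix an integer $R$. Define the \emph{level} of $x$ to be $\rho(x)=|x|$ when separating towards the outside, and $\rho(x)=20R-|x|$ when separating towards the inside. Set
\[
q_\pm=\La_R((\pm10R,0)),\qquad Q_\pm=\La_{5R}((\pm10R,0)).
\]
For finite sets $A,B\subset\{\rho\le R\}$, consider two events.
\begin{itemize}
\item $\Arm(A,B)$: within $\{\rho\le3R\}$, both $A$ and $B$ are connected to $\{\rho=3R\}$, but not to each other.
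\item $\Sep(A,B)$: the clusters $\Cl(A)$ and $\Cl(B)$ are disjoint and contained in $\{\rho<10R\}$; one of them meets $q_+$ and avoids $Q_-$, and the other meets $q_-$ and avoids $Q_+$.
\end{itemize}
By a \emph{product measure} we mean independent percolation with arbitrary edge parameters in $[0,1]$, only finitely many of which are non-zero. This allows us to condition on edges and to delete them.

\begin{thm}[Cluster separation]\label{thm:sep}
There exist $c>0$ and $R_0$ such that the following holds. Let $R\ge R_0$, let $p$ be $R$-regular and let $\mu$ be a product measure with parameter $p$ on $E(\Ann(R,19R))$. Then, in either direction and for all finite $A,B\subset\{\rho\le R\}$,
\[
\mu[\Sep(A,B)]\ge c\,\mu[\Arm(A,B)].
\]
\end{thm}

As in the planar result of \cite{GMM26}, the constant is uniform over the configuration near $A$ and $B$.

\medskip\noindent
\textbf{Structure of the paper.} Section~\ref{sec:tools} collects gluing tools, and Section~\ref{sec:sep} proves Theorem~\ref{thm:sep}. Section~\ref{sec:window} treats the scales below the correlation length. Section~\ref{sec:beyond} treats those above it and completes the proof of Theorem~\ref{thm:main}.

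\section{Explorations and gluing}\label{sec:tools}

An exploration reveals edges one by one, each chosen as a function of those already seen. Under a product measure, the edges that are unrevealed at a stopping time keep their original law. An edge \emph{touches} a set $K$ if it has an endpoint in $K$, and a path is \emph{off} $K$ if it avoids $K$. Given $\Cl(X)$, the edges not touching it keep their original law.

\subsection{Gluing through a circuit}

The first lemma is a variant of the gluing lemmas of \cite{DST16,NTW17}, and especially of \cite[Lemma~3.2]{BS17}. We prove it because we need arbitrary sources and arbitrary conditioning.

Two facts will be used here and in Lemma~\ref{lem:select}. First, when a connection occurs, all simple open paths realising it visit its pivotal edges in the same order. Second, suppose that a map $\om\mapsto h$ opens some edges of a single column, that these have parameter $p$, and that the column can be recovered from $h$. Then the preimages of $h$ have total mass at most $p^{-k}\mu[h]$.

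\begin{lem}\label{lem:glue}
Let $\mu$ be a product measure with parameter $p$ on $E(\La_s\setminus\La_r)$. Write $\Cr(X)$ for the event that $\Cl(X)$ contains an open path from $\La_r$ to $\partial\La_s$. For any sets $X,X'$,
\[
\mu[X\lr X']\ge c\,\PP_p[\Circ(r,s)]\,\mu[\Cr(X)\cap\Cr(X')].
\]
\end{lem}

\begin{proof}
Order the surrounding circuits, and let $\Gamma(\om)$ be the first open one. Take $\om\in\Circ(r,s)\cap\Cr(X)$ with $X\nlr\Gamma(\om)$. Some $v\in\Gamma(\om)$ shares its column with a vertex of $\Cl(X)$. Let $\sigma$ be the vertical segment from $v$ to a nearest such vertex, and obtain $h$ by opening $\sigma$.

In $h$, the last edge $e$ of $\sigma$ is the only open edge leaving $\Cl_\om(X)$, so it lies on no open circuit. Either $\Gamma(h)=\Gamma(\om)$, or $\Gamma(h)$ uses an edge of $\sigma$ other than $e$. In both cases, $\Gamma(h)$ meets $\sigma$ and avoids $\Cl_\om(X)$. Hence $e$ is pivotal for the connection from $\Gamma(h)$ to $X$, and the first pivotal edge of this connection lies in $\sigma$. This recovers the column from $h$.

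Start from $\Circ(r,s)\cap\Cr(X)\cap\Cr(X')$, whose probability is bounded below by FKG. Apply the map to $X$ if necessary, and then to $X'$ if necessary. Each step costs a factor of at most $1+p^{-k}$, and at the end $X\lr X'$.
\end{proof}

\begin{lem}\label{lem:tube}
There exists $\alpha>0$ such that the following holds whenever $p$ is $n$-regular.
\begin{enumerate}[label=(\roman*)]
\item For $1\le r\le s\le n$, we have $c(r/s)^{1/2}\le\pi_1(p;r,s)\le C(r/s)^\alpha$.
\item If $S$ is covered by $J$ boxes of radius $\ell\le n$, then with probability at least $\kappa^J$ every cluster meeting $S$ has diameter at most $10\ell$. This remains true after deleting any set of edges.
\item Let $100\ell\le n$ and let $z_0,\dots,z_J\in\Z^2$ satisfy $|z_i-z_{i-1}|\le\ell$. With probability at least $c^{J+1}$, $\La_\ell(z_0)$ is connected to $\La_\ell(z_J)$ in $\bigcup_i\La_{100\ell}(z_i)$.
\end{enumerate}
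\end{lem}

\begin{proof}
Independence of disjoint annuli gives the upper bound in (i), and FKG gives (ii). A circuit realising $\Circ(s,5s)$ meets one of $Cs/r$ boxes $\La_r(z)$ centred on the positive horizontal axis. It then contains two edge-disjoint paths from that box to $\partial\La_s(z)$. By BK, $\kappa\le C(s/r)\pi_1(p;r,s)^2$.

For (iii), let $a_i$ be the probability that $X=\La_\ell(z_0)$ is connected to $X'=\La_\ell(z_i)$ in the union. If $|z_i-z_0|\le13\ell$, apply Lemma~\ref{lem:glue} around $z_0$ with radii $14\ell$ and $70\ell$. Together with FKG and (i), it gives $a_i\ge c$. Otherwise $X$ lies outside $\La_{10\ell}(z_{i-1})$, and the same lemma around $z_{i-1}$, with radii $2\ell$ and $10\ell$, gives $a_i\ge ca_{i-1}$.
\end{proof}

\subsection{Gluing to exactly one of two clusters}

A \emph{tube} is a finite union $T$ of columns, together with a start $Y\subset T$ and an end $Y'\subset T$. A \emph{crossing} is a path in $T$ from $Y$ to $Y'$. A set $K$ \emph{blocks} $T$ if every crossing visits a column that intersects $K$.

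Fix sets $A,B$. Call $\om$ \emph{suitable} for $T$ if $A\nlr B$ and if $\Cl(A\cup B)$ blocks $T$ and avoids $Y\cup Y'$. The two clusters may be intertwined in $T$ in any manner. The next lemma attaches $Y$ to one of them and leaves the other intact.

\begin{lem}[Selective gluing]\label{lem:select}
Let $\mu$ be a product measure with parameter $p$ on $E(T)$, and suppose that the event $G$ that $T$ has an open crossing has probability $g>0$. There is a randomised procedure which, given a suitable $\om$, either fails or returns a configuration $h$ and a \emph{winner} in $\{A,B\}$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $h$ is obtained from $\om$ by opening edges of $T$. In $h$, the winner is connected to $Y$, and the loser has the same cluster as in $\om$.
\item The probabilities $\psi^A(\om)$ and $\psi^B(\om)$ that $A$ and $B$ win have sum at least $1/2$. They depend only on $\om|_{E(T)}$, $\Cl(A)\cap T$ and $\Cl(B)\cap T$.
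\item For every $h$, we have $\sum_{\om\text{ suitable}}\mu[\om]\,\mathbf P[\om\mapsto h]\le Cg^{-1}\mu[h]$, where $\mathbf P$ refers to the randomness of the procedure.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{The coupling.} We use the standard increasing coupling of $\mu$ and $\mu[\,\cdot\mid G]$ along an exploration; see e.g.\ \cite{DM22} for such couplings. Edges $e_1,e_2,\dots$ are successively \emph{declared} open or closed. Let $V_t$ be the set of vertices joined to $Y$ by edges declared open up to time $t$. The edge $e_t$ is the first undeclared edge of $E(T)$ touching $V_{t-1}$, and the process ends at the time $\tau$ when none is left. Each step adds at most one vertex to $V_t$.

Let $M_t$ be the probability of $G$ given that $e_1,\dots,e_t$ have their declared values. Let $M_t^0$ be the same quantity with $e_t$ closed, and set
\[
\lambda_t=1-M_t^0/M_{t-1}\in[0,1].
\]
If $\om(e_t)=1$, declare $e_t$ open. If $\om(e_t)=0$, declare it open with probability $\lambda_t$. Let $\om^t\ge\om$ be $\om$ with $e_1,\dots,e_t$ set to their declared values. Since $M_t$ stays positive and $G$ is decided at time $\tau$, we have $\om^\tau\in G$ for every $\om$.

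When $\om$ has law $\mu$, the edge $e_t$ is declared closed with probability $(1-p)M_t^0/M_{t-1}$. This is its conditional probability of being closed given $G$ and the earlier declarations. The undeclared edges keep their law. Therefore
\begin{equation}\label{eq:density}
\sum_\om\mu[\om]\,\mathbf P[\tau\ge t,\ \om^t=h]=\mu[h]\,\frac{M_t(h)}g\le\frac{\mu[h]}g\qquad\text{for }t\le\tau(h).
\end{equation}
Here and below, $M_t(h)$, $e_t(h)$, $\lambda_t(h)$ and $\tau(h)$ are computed with the values of $h$ as declared values.

\medskip\noindent
\textbf{The procedure.} Let $\om$ be suitable. For $X\in\{A,B\}$, let $\tau_X$ be the first time at which $V_t$ meets $\Cl_\om(X)$, or $\infty$ if there is none. Before $\tau_X$, the cluster of $X$ in $\om^t$ is $\Cl_\om(X)$. From $\tau_X$ on, $X\lr Y$ in $\om^t$. Put
\[
H_X=\sum_{t\le\tau_X\wedge\tau}\lambda_t\,\mathbf 1\{e_t\text{ touches }\Cl_\om(X)\}.
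\]
An edge counted in this sum is closed in $\om$, and is declared open precisely when $t=\tau_X$. So, for every suitable $\om$,
\begin{equation}\label{eq:hazard}
\mathbf E[H_X]=\mathbf P[\tau_X<\infty]\le1 .
\end{equation}
There are three cases.
\begin{enumerate}[label=(\alph*)]
\item Both times are finite. The loser is the set $X$ with the larger time. Fail if $H_X>4$, and otherwise return $\om^{\tau_X-1}$.
\item Exactly one time is finite. The corresponding set wins. Return $\om^\tau$.
\item Neither time is finite. Take the first simple open crossing $\gamma$ in $\om^\tau$, and its first vertex $v$ whose column meets $\Cl(A\cup B)$. Open the vertical segment $\sigma$ from $v$ to a nearest vertex of $\Cl(A\cup B)$, and return the result. The set whose cluster contains that vertex wins.
\end{enumerate}
Property (i) and the locality in (ii) hold by construction. By \eqref{eq:hazard} and Markov's inequality, the procedure fails with probability at most $1/2$.

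\medskip\noindent
\textbf{The density bound.} Fix $h$. Suppose that it is returned in case (a), with loser $X$ and $\tau_X=t$. Then $\Cl_h(X)=\Cl_\om(X)$, so $e_t(h)$ touches $\Cl_h(X)$ and
\[
\sum_{u\le t}\lambda_u(h)\,\mathbf 1\{e_u(h)\text{ touches }\Cl_h(X)\}\le4 .
\]
These two conditions involve only $h$, $X$ and $t$, and the sum of $\lambda_t(h)$ over all $t$ satisfying them is at most $4$. By \eqref{eq:density} at time $t-1$, each such $t$ contributes at most $\lambda_t(h)\mu[h]/g$. Case (a) thus contributes at most $8\mu[h]/g$. Case (b) contributes at most $\mu[h]/g$.

In case (c), the last edge of $\sigma$ is pivotal in $h$ for the connection from $Y\cup Y'$ to $A\cup B$. The two halves of $\gamma$ are edge-disjoint paths from $Y\cup Y'$ to $v$, so the first pivotal edge lies in $\sigma$. The column is therefore recoverable, and this case contributes at most $p^{-k}\mu[h]/g$.
\end{proof}

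\section{Separation in an annulus: Proof of Theorem~\ref{thm:sep}}\label{sec:sep}

Lemma~\ref{lem:select} does not let us choose the winner. We will use two distant tubes, and stop an exploration at a moment when they favour different winners. Fix all quantities as in Theorem~\ref{thm:sep}.

\subsection{Trimming the clusters and choosing tubes}

Let $\mathcal E$ be the event that $A\nlr B$ and that both $\Cl(A)$ and $\Cl(B)$ reach level $2R$ but not level $3R$. We claim that
\begin{equation}\label{eq:trim}
\mu[\mathcal E]\ge c\,\mu[\Arm(A,B)].
\end{equation}
Condition on the cluster $K$ of $A$ in $\{\rho\le3R\}$, assuming that it reaches level $2R$ and avoids $B$. The event that $B$ reaches level $2R$ off $K$ is independent of the event that no open path off $K$ joins levels $2R$ and $3R$. The latter has probability at least $c$ by Lemma~\ref{lem:tube}(ii). When both occur, $\Cl(B)$ is as required and avoids $A$. Now condition on $\Cl(B)$ and repeat the argument for $A$. This proves \eqref{eq:trim}.

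Next, project to the plane and rescale by $1/R$. Let $\delta=1/50$. A curve from level $1$ to level $2$ visits a square of the grid $\delta\Z^2$ at any prescribed intermediate level, and leaves the concentric square of side $3\delta$. It therefore crosses, between its long sides, a $\delta\times3\delta$ grid rectangle lying within $2\delta$ of that level.

On $\mathcal E$, we obtain in this way two rectangles crossed by $\Cl(A)$, near levels $1.2$ and $1.4$, and two crossed by $\Cl(B)$, near levels $1.6$ and $1.8$. The number of possible quadruples is an absolute constant. Fix one for which the event $\mathcal E'\subset\mathcal E$ that these four crossings occur satisfies $\mu[\mathcal E']\ge c\,\mu[\mathcal E]$.

For each quadruple, choose once and for all two disjoint simple polygonal arcs $\gamma_+,\gamma_-$ in the open annulus between levels $1$ and $10$, such that
\begin{itemize}
\item $\gamma_\pm$ starts in the interior of $q_\pm$, ends at level $4$ and avoids $Q_\mp$;
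\item $\gamma_+$ runs straight through the first and third rectangles along their long axes, and meets them nowhere else; $\gamma_-$ does the same for the second and fourth.
\end{itemize}
To construct them, start from $Q_+$, $Q_-$, the four rectangles and the two endpoints, and join these disjoint pieces one connection at a time. No loop is ever closed, so the unused part of the annulus stays connected.

Return to the original scale. For a small absolute constant $\eta>0$, let $T_\pm$ and $W_\pm$ be the sets of vertices within distance $\eta R$ and $2\eta R$ of $\gamma_\pm$, respectively. The start $Y_\pm$ and the end $Y'_\pm$ of $T_\pm$ are boxes of radius $\eta R/200$ at the endpoints of $\gamma_\pm$. For $\eta$ small and $R\ge R_0$, the following hold.
\begin{itemize}
\item The sets $W_\pm$ lie in $\{R<\rho<10R\}$ and are at distance at least $2$ from each other. Also $W_\pm\cap Q_\mp=\varnothing$ and $Y_\pm\subset q_\pm$.
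\item Every crossing of $T_\pm$ traverses its two rectangles between their short sides. Hence, on $\mathcal E'$, \emph{each of $\Cl(A)$ and $\Cl(B)$ blocks both tubes}.
\item Each tube has an open crossing with probability at least $c$, by Lemma~\ref{lem:tube}(iii).
\end{itemize}
Write $\psi_\pm^A,\psi_\pm^B$ for the winning probabilities of Lemma~\ref{lem:select} in $T_\pm$.

\subsection{Exposing the clusters}

Consider two explorations. The first reveals the cluster of $A$ completely and then that of $B$. The second does the same in the opposite order. At each step, we reveal one edge touching the part of the current cluster found so far.

A \emph{state} $\mathsf s$ consists of the revealed edges, their values, and the sets $S_A$ and $S_B$ of vertices joined to $A$ and $B$ by revealed open edges. It is \emph{valid} if $S_A$ and $S_B$ are disjoint subsets of $\{\rho<3R\}$, and one of them is completely explored and blocks both tubes. Given a valid state, $A\nlr B$, and $\Cl(X)$ is the set of vertices joined to $S_X$ by unrevealed open edges.

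Fix a valid state. Let $Z_\pm$ be the union of those clusters of unrevealed open edges that meet $T_\pm$. Let $\mathcal W_\pm$ be the event that all these clusters have diameter at most $\eta R/2$. It depends only on $E(W_\pm)$, and $\mu[\mathcal W_\pm\mid\mathsf s]\ge c$ by Lemma~\ref{lem:tube}(ii). On $\mathcal W_\pm$, the configuration is suitable for $T_\pm$, because $Y_\pm\cup Y'_\pm$ is far from $S_A\cup S_B$. We may thus define
\[
a_\pm(\mathsf s)=\mu\big[\mathbf 1_{\mathcal W_\pm}\psi^A_\pm\,\big|\,\mathsf s\big],\qquad
b_\pm(\mathsf s)=\mu\big[\mathbf 1_{\mathcal W_\pm}\psi^B_\pm\,\big|\,\mathsf s\big].
\]
By Lemma~\ref{lem:select}(ii),
\begin{equation}\label{eq:label}
\max\{a_\pm(\mathsf s),b_\pm(\mathsf s)\}\ge c .
\end{equation}
Give $T_\pm$ the \emph{label} $A$ if $a_\pm\ge b_\pm$, and the label $B$ otherwise. Labels have two properties.
\begin{enumerate}[label=(L\arabic*)]
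\item The label of $T_\pm$ depends only on the revealed edges of $E(W_\pm)$, their values, and the sets $S_A\cap W_\pm$ and $S_B\cap W_\pm$. Indeed, on $\mathcal W_\pm$, these data and the unrevealed edges of $E(W_\pm)$ determine $\Cl(A)\cap T_\pm$ and $\Cl(B)\cap T_\pm$.
\item If $S_B\cap W_\pm=\varnothing$, then $b_\pm=0$ and the label is $A$. If $S_A\cap W_\pm=\varnothing$, then $a_\pm=0$ and the label is $B$.
\end{enumerate}
A valid state is \emph{exposed} if the two tubes have different labels. The next lemma is our counterpart to the left--right alternative of \cite{GMM26}.

\begin{lem}[Exposition]\label{lem:expose}
For every $\om\in\mathcal E'$, at least one of the two explorations passes through an exposed state.
\end{lem}

\begin{proof}
Follow each exploration from the moment its first cluster is complete. From then on, all its states are valid. By (L2), the pair of labels starts at $(A,A)$ in the first exploration and at $(B,B)$ in the second. Both explorations end in the same state, so the pair changes during at least one of them. No edge touches both $W_+$ and $W_-$, so by (L1) a step changes at most one label. The state just after the first change is exposed.
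\end{proof}

\subsection{From exposition to separation}

By Lemma~\ref{lem:expose}, one of the explorations reaches an exposed state with probability at least $\mu[\mathcal E']/2$. Stop it at the first such state $\mathsf s$. Say that $T_+$ has label $A$ and $T_-$ has label $B$; the other case is symmetric.

Given $\mathsf s$, the variables $\mathbf 1_{\mathcal W_+}\psi_+^A$ and $\mathbf 1_{\mathcal W_-}\psi_-^B$ are independent. They are determined by $Z_\pm$ and the edges touching $Z_\pm$. Let $\mathcal W_0$ be the event that no path of unrevealed open edges off $Z_+\cup Z_-$ joins levels $3R$ and $4R$. Given $Z_\pm$ and the edges touching them, $\mathcal W_0$ has probability at least $c$. By \eqref{eq:label},
\begin{equation}\label{eq:weight}
\mu\big[\mathbf 1_{\mathcal W_+\cap\mathcal W_-\cap\mathcal W_0}\,\psi_+^A\,\psi_-^B\,\big|\,\mathsf s\big]\ge c .
\end{equation}

Take $\om\in\mathcal W_+\cap\mathcal W_-\cap\mathcal W_0$. Then $\Cl_\om(A\cup B)\subset\{\rho<4R\}$. Every other cluster of $\om$ consists of unrevealed edges, so if it meets $T_\pm$ it lies in $W_\pm$.

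Run the procedure of Lemma~\ref{lem:select} in $T_+$, and suppose that $A$ wins. The cluster of $A$ now meets $Y_+$ and has grown only inside $W_+$, while that of $B$ is unchanged. The new configuration is suitable for $T_-$, with the same winning probabilities as $\om$. Run the procedure in $T_-$, and suppose that $B$ wins. The resulting configuration belongs to $\Sep(A,B)$.

Applying Lemma~\ref{lem:select}(iii) twice, followed by \eqref{eq:weight} and \eqref{eq:trim}, we obtain
\[
\mu[\Sep(A,B)]\ge c\,\mu[\mathcal E']\ge c'\mu[\Arm(A,B)].
\]
This proves Theorem~\ref{thm:sep}.\qed

\subsection{Linking two annuli}

We will use Theorem~\ref{thm:sep} in the following form.

\begin{prop}\label{prop:link}
Let $R,p,\mu$ be as in Theorem~\ref{thm:sep}. Let $A,B\subset\La_R$, and let $A',B'\subset\{|x|\ge19R\}$ be finite. Let $\mathcal L$ be the event that, possibly after exchanging $A'$ and $B'$,
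\[
A\lr A',\qquad B\lr B'\qquad\text{and}\qquad A\cup A'\nlr B\cup B'.
\]
Then $\mu[\mathcal L]\ge c\,\mu[\Arm(A,B)]\,\mu[\Arm(A',B')]$, where the first arm event is taken towards the outside and the second towards the inside.
\end{prop}

\begin{proof}
The events $\Sep(A,B)$ and $\Sep(A',B')$ depend on disjoint sets of edges, and are therefore independent. When both occur, the four clusters are disjoint. Given these clusters, with probability at least $c$ no open path off them joins $Q_+$ to $Q_-$. After relabelling the sources, which costs a factor $4$, Theorem~\ref{thm:sep} gives the required lower bound for the event
\[
\{A\lr q_+,\ A'\lr q_+,\ B\lr q_-,\ B'\lr q_-\}\cap\{A\cup A'\cup Q_+\nlr B\cup B'\cup Q_-\}.
\]
The disconnection does not depend on $E(Q_+)\cup E(Q_-)$. When it holds, the clusters of $B,B'$ do not depend on $E(Q_+)$, and those of $A,A'$ do not depend on $E(Q_-)$. Condition on the edges outside $E(Q_+)$ and join $A$ to $A'$ by Lemma~\ref{lem:glue} in $Q_+\setminus q_+$. Then join $B$ to $B'$ in $Q_-$ in the same way.
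\end{proof}

\section{Inside the critical window}\label{sec:window}

We follow the general scheme of \cite{Kes87,Nol08}, with substitutes for its remaining planar ingredients. Put
\[
w(p;n)=n^2\pi_4(p;n),\qquad w(n)=w(p_c;n).
\]

\subsection{Cut sets}

We need a block version of the quantity $\varphi_p(S)$ of Duminil-Copin and Tassion \cite{DT16}. Fix $2\le m\le r$. A \emph{block} is a box $\La_m(z)$ with $z\in m\Z^2$. A set $K\subset\La_r\setminus\La_m$ is an \emph{$r$-cut} if every path from $\La_m$ to $\partial\La_r$ visits a column intersecting $K$. Let $\varphi_p(K)$ be the expected number of blocks that meet $K$ and are connected to $\La_m$ in $\La_r\setminus K$. Then
\begin{equation}\label{eq:phi}
\pi_1(p;m,s+2r)\le\varphi_p(K)\,\pi_1(p;m,s)\qquad\text{for all }s\ge m .
\end{equation}
To see this, split a simple open path from $\La_m$ to $\partial\La_{s+2r}$ at its first visit to a block $\La_m(z)$ meeting $K$. Each vertex of $K$ lies in a block together with its column and its neighbours, so the first piece stays in $\La_r\setminus K$. The second piece joins $\La_m(z)$ to $\partial\La_s(z)$. The BK inequality gives \eqref{eq:phi}.

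\subsection{Quasi-multiplicativity}

\begin{prop}\label{prop:qm}
Let $p$ be $n$-regular, $2\le r\le s\le10n$ and $j\in\{1,4\}$. Then, for every edge $e$,
\begin{gather}
\pi_j(p;r)\,\pi_j(p;r,s)\asymp\pi_j(p;s)\asymp\pi_j(p;2s),\qquad\PP_p[A_4(e,s)]\asymp\pi_4(p;s),\label{eq:qm}\\
w(p;s)\ge c\,(s/r)^\alpha\,w(p;r).\label{eq:growth}
\end{gather}
\end{prop}

\begin{proof}
\textbf{Fixed aspect ratios.} For $r\le20n$ and $M\ge1$,
\begin{equation}\label{eq:fixed}
\pi_1(p;r,Mr)\ge\pi_4(p;r,Mr)\ge c(M).
\end{equation}
Indeed, take the two straight tubes from $(\pm r/2,0)$ to $(\pm2Mr,0)$ given by Lemma~\ref{lem:tube}(iii) with $\ell=r/10^4$, and ask that both be crossed. Lemma~\ref{lem:tube}(ii), applied to the remaining edges, keeps them disconnected from each other.

\medskip\noindent
\textbf{Proof of \eqref{eq:qm}.} We claim that, for $R_0\le R\le n$ and any $s\ge19R$,
\begin{equation}\label{eq:extend}
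\begin{aligned}
\pi_1(p;s)&\ge c\,\pi_1(p;5R)\,\pi_1(p;R,s),\\
\PP_p[A_4(e,s)]&\ge c\,\PP_p[A_4(e,3R)]\,\pi_4(p;17R,s).
\end{aligned}
\end{equation}
The first line follows from Lemma~\ref{lem:glue} and FKG. For the second, let $e=uv$ be centred at the origin. Delete $e$ and all edges outside $\La_s$, and order the vertices of $\partial\La_s$. For each $b\in\partial\La_s$, apply Proposition~\ref{prop:link} with
\[
A=\{u\},\qquad B=\{v\},\qquad A'=\{x\in\partial\La_s:x<b\},\qquad B'=\{b\}.
\]
As $b$ varies, the events $\Arm(A',B')$ cover $A_4(17R,s)$: given two crossing clusters, take for $b$ the later of their first vertices on $\partial\La_s$. On the other hand, $\mathcal L$ implies $A_4(e,s)$, and forces $b$ to be the first boundary vertex of $\Cl(u)$ or of $\Cl(v)$. So $\mathcal L$ occurs for at most two values of $b$. Summing over $b$ proves \eqref{eq:extend}.

Apply \eqref{eq:extend} with $2s$ in place of $s$ and $R=\lceil s/17\rceil$. With \eqref{eq:fixed}, this shows that doubling the radius changes $\pi_1(p;s)$ and $\PP_p[A_4(e,s)]$ by bounded factors. Next, take $R=\max(r,R_0)$ if $s\ge19R$, and use doubling alone otherwise. This gives
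\[
\pi_1(p;s)\ge c\,\pi_1(p;r)\pi_1(p;r,s),\qquad\PP_p[A_4(e,s)]\ge c\,\PP_p[A_4(e,r)]\,\pi_4(p;r,s).
\]
The reverse inequalities follow from independence and doubling. The case $r=2$ compares the different edges $e$.

\medskip\noindent
\textbf{Proof of \eqref{eq:growth}.} By \eqref{eq:qm} and Lemma~\ref{lem:tube}(i), it suffices to show that
\begin{equation}\label{eq:five}
(s/m)^2\,\pi_4(p;m,s)\,\pi_1(p;m,2s)\ge c\qquad\text{for }10\le5m\le s\le n/100 .
\end{equation}
Work in $\La_{200s}$. Let $\mathcal K$ be the set of clusters that avoid $\La_{4s}$ and contain a circuit realising $\Circ(20s,100s)$. It is non-empty with probability at least $\kappa^2$. For $K\in\mathcal K$, the set $K\cap\La_{100s}$ is a $100s$-cut, and $\varphi_p(K\cap\La_{100s})\ge c$ by \eqref{eq:phi} and \eqref{eq:qm}. The event $\{K\in\mathcal K\}$ depends only on the edges touching $K$. Summing over $K$ therefore yields
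\[
c\le\sum_z\EE_p\Big[\mathbf 1\{\La_m\lr\La_m(z)\}\cdot\#\{K\in\mathcal K:K\cap\La_m(z)\ne\varnothing\}\Big],
\]
where the sum is over the at most $C(s/m)^2$ blocks meeting $\La_{100s}\setminus\La_{4s}$.

Fix $z$ and condition on $\Cl(\La_m)$. Each $K$ counted above contains a path from $\La_m(z)$ to $\partial\La_s(z)$ off $\Cl(\La_m)$. If $u\le1-\kappa$ is the conditional probability that such a path exists, then BK bounds the expected number of disjoint ones by $u/\kappa$. When such a path exists and $\La_m\lr\La_m(z)$, both $A_1(m,2s)$ and the translate of $A_4(m,s)$ by $z$ occur. These two events are independent, and \eqref{eq:five} follows.
\end{proof}

\subsection{Stability}

When Russo's formula is applied in the plane, edges near the boundary are controlled by half-plane arm estimates. Here we average over the position of the boundary instead. Fix an edge $e_0$ centred at the origin. For $\ell\ge1$, let $(G_t)$ be one of the four families
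\[
\Circ(2\ell-t,4\ell+t),\qquad\{\La_{2\ell-t}\nlr\partial\La_{4\ell+t}\},\qquad A_1(4\ell+t),\qquad A_4(e_0,4\ell+t),
\]
and put $F_\ell(p)=\frac1\ell\sum_{t=1}^\ell\PP_p[G_t]$. Let $H$ be the sure event in the first two cases, $A_1(\ell)$ in the third and $A_4(e_0,\ell)$ in the fourth.

\begin{lem}\label{lem:deriv}
If $p$ is $\ell$-regular, then $|F_\ell'(p)|\le C\,w(p;\ell)\,\PP_p[H]$.
\end{lem}

\begin{proof}
We may assume that $\ell$ is large. In this proof, $\pi_j$ and $w$ are taken at the parameter $p$. Let $D_t$ be $\Ann(2\ell-t,4\ell+t)$ in the first two cases and $\La_{4\ell+t}$ in the others. For $t\ge-\ell/2$, the event $G_t$ depends only on $E(D_t)$, and the family is monotone in $t$. By Russo's formula, it suffices to bound the expected number of pivotal edges for $G_t$, averaged over $t$.

The \emph{depth} of an edge $f$ of $D_t$ is the largest $i$ such that $\La_i(f)$ avoids the boundary of $D_t$, or $0$ if there is none. If $f$ is pivotal and has depth at least $i$, then $A_4(f,i)$ occurs, provided in the last two cases that $\La_i(f)$ avoids $e_0$. Indeed, $f$ lies on a path or circuit that leaves $\La_i(f)$ on both sides of $f$. An open path in $\La_i(f)$ between the endpoints of $f$ could replace $f$ without changing connections or winding numbers.

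\medskip\noindent
\textbf{Edges of depth at least $\ell/10$.} In the first two cases, these contribute at most $Cw(\ell)$. In the last two, let $i$ be the distance from $f$ to the origin. If $f$ is pivotal, three independent events occur: the arm event from the origin to distance $i/2$, the event $A_4(f,i/100)$, and $A_j(2i+2,4\ell)$. The last is omitted if $2i+2>4\ell$. By \eqref{eq:qm}, this has probability at most $C\pi_4(i)\PP_p[H]$. By \eqref{eq:growth}, the sum over $f$ is at most $Cw(\ell)\PP_p[H]$.

\medskip\noindent
\textbf{Edges near the boundary.} For $d\in\{1,2,4,\dots\}$ with $d\le\ell/4$, consider the edges with depth in $[d-1,2d-1)$. There are at most $C\ell d$ of them. Let $N_t$ be the number of those for which $A_4(f,d-1)$ occurs. Note that $N_t$ is independent of $H$.

For two edges at distance $i\le2d$, both events occur with probability at most
\[
\pi_4(i/3)^2\,\pi_4(2i+2,d-1)\le C\pi_4(i)\pi_4(d),
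\]
with the same convention for an empty annulus. Edges further apart give independent events. Hence, by \eqref{eq:growth},
\begin{equation}\label{eq:moments}
\EE_p[N_t]\le C\,\tfrac\ell d\,w(d),\qquad\operatorname{Var}_p(N_t)\le C\,\tfrac\ell d\,w(d)^2 .
\end{equation}

None of these edges belongs to $E(D_{t-2d})$. So if $f$ is pivotal for $G_t$, then $J_t=G_t\triangle G_{t-2d}$ occurs for one of the two values of $f$, and $H$ occurs as well. The expected number of pivotal edges in this class is therefore at most $C\,\EE_p[N_t\mathbf 1_{J_t\cap H}]$. Write $u_t=\PP_p[J_t\mid H]$. By Cauchy--Schwarz and \eqref{eq:moments},
\[
\EE_p[N_t\mathbf 1_{J_t}\mid H]\le C\,w(d)\Big(\tfrac\ell d\,u_t+\sqrt{\tfrac\ell d\,u_t}\Big).
\]
By monotonicity, $J_t$ occurs for at most $2d$ values of $t$, so the average of $u_t$ is at most $2d/\ell$. The average of the last display is thus at most $Cw(d)$. Summing over $d$ with \eqref{eq:growth} concludes the proof.
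\end{proof}

\begin{prop}\label{prop:stab}
There exists $c_0>0$ such that, with $\Delta_n=c_0/w(n)$, every $p$ with $|p-p_c|\le\Delta_n$ is $n$-regular and satisfies $\pi_j(p;\ell)\asymp\pi_j(\ell)$ for $\ell\le n$ and $j\in\{1,4\}$.
\end{prop}

\begin{proof}
By \eqref{eq:RSW}, the first two averages $F_\ell$ are at least $2\kappa$ at $p_c$. Let $U\subset I$ be the largest interval containing $p_c$ on which, for all $\ell\le n$, the first two averages are at least $\kappa$ and the last two are within a factor $2$ of their values at $p_c$.

Every $p\in U$ is $n$-regular. By \eqref{eq:qm}, it satisfies $\pi_j(p;\ell)\asymp\pi_j(\ell)$ for $\ell\le n$, and then $w(p;\ell)\le Cw(n)$ by \eqref{eq:growth}. By Lemma~\ref{lem:deriv}, the first two averages and the logarithms of the last two are $Cw(n)$-Lipschitz on $U$. Also $\inf_nw(n)>0$. If $c_0$ is small, all the conditions defining $U$ are thus strict on $U\cap[p_c-\Delta_n,p_c+\Delta_n]$. By continuity, $U$ contains this whole interval.
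\end{proof}

\section{Beyond the critical window: Proof of Theorem~\ref{thm:main}}\label{sec:beyond}

\subsection{Leaving the window}

We now run the sharpness argument of \cite{DT16} with blocks in place of edges. The uniformity of Theorem~\ref{thm:sep} in the conditioning is essential here, since we have no crossing estimates at scales above the block size.

\begin{prop}\label{prop:leave}
For all large $m$,
\begin{enumerate}[label=(\roman*)]
\item if $p\ge p_c+\Delta_m$, then $\PP_p[\La_{5m}\lr\infty]\ge c$;
\item if $p\le p_c-\Delta_m$, then $\pi_1(p;m,s)\le Ce^{-cs/m}$ for all $s\ge m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $|p-p_c|\le\Delta_m$, $N\ge100m$ and $N<r\le2N$. Work in $\La_r$, with $X=\La_m$ and $X'=\partial\La_r$. Call a block $\La_m(z)$ \emph{interior} if $3m<|z|<r-2m$.

Take an interior block, let $R=\lceil m/17\rceil$, and let $e=uv$ be an edge of $\La_{R/2}(z)$. Apply Proposition~\ref{prop:link} around $z$, with $e$ deleted and with sources $\{u\},\{v\},X,X'$. With Propositions~\ref{prop:qm} and~\ref{prop:stab}, it gives
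\[
\PP_p[e\text{ is pivotal for }X\lr X']\ge c\,\pi_4(m)\,\PP_p[X\lr\La_m(z),\ X'\lr\La_m(z),\ X\nlr X'].
\]
The boxes $\La_{R/2}(z)$ are disjoint. By Russo's formula,
\begin{equation}\label{eq:russo}
\tfrac{d}{dp}\pi_1(p;m,r)\ge c\,w(m)\,\EE_p\big[\#\{\text{interior blocks meeting $\Cl(X)$ and $\Cl(X')$}\};\ X\nlr X'\big].
\end{equation}

Condition on $K=\Cl(X')$, and suppose that it avoids $\La_{5m}$. Then $K$ is an $r$-cut, and the expected number of blocks meeting both clusters is $\varphi_p(K)$. Those that are not interior have $|z|\ge r-2m$. There are at most $CN/m$ of them, and there are none unless the radius $D=\sup\{|x|:x\lr\La_m\text{ in }\Sl\}$ lies in $[r-3m,r)$. This happens for at most $3m$ values of $r$.

Let $\Theta_N(p)=\frac1N\sum_{r=N+1}^{2N}\pi_1(p;m,r)$. Let $\varphi^*_N(p)$ be the minimum of $\varphi_p(K)$ over all $r$-cuts with $N<r\le2N$; it is increasing in $p$. Averaging \eqref{eq:russo} over $r$ gives
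\begin{equation}\label{eq:diff}
\Theta_N'(p)\ge c\,w(m)\Big(\varphi^*_N(p)\big(1-\pi_1(p;5m,N)\big)-C\,\PP_p[N/2\le D<\infty]\Big).
\end{equation}

For $p\ge p_c$ we have $\varphi_N^*(p)\ge1$. Otherwise \eqref{eq:phi} would give exponential decay, contradicting Lemma~\ref{lem:tube}(i) at $p_c$. Integrate \eqref{eq:diff} from $p_c$ to $p_+=p_c+\Delta_m$ and let $N\to\infty$. The last term vanishes by dominated convergence, leaving
\[
\PP_{p_+}[\La_m\lr\infty]\ge c\,\big(1-\PP_{p_+}[\La_{5m}\lr\infty]\big).
\]
This proves (i).

For (ii), take $N=Mm$ and $p_-=p_c-\Delta_m$. For $p\le p_c$, each of $\Theta_N(p)$, $\pi_1(p;5m,N)$ and $\PP_p[D\ge N/2]$ is at most $CM^{-\alpha}$. If $\varphi_N^*(p_-)\ge1/2$, integrating \eqref{eq:diff} over $[p_-,p_c]$ gives $CM^{-\alpha}\ge c$. For a large constant $M$ we therefore have $\varphi_N^*(p_-)<1/2$. Iterating \eqref{eq:phi} proves (ii).
\end{proof}

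From now on, $p\ne p_c$ is close to $p_c$ and
\[
m=m(p)=\max\{n:|p-p_c|\le\Delta_n\}.
\]
By \eqref{eq:growth}, $m$ is finite, and it tends to infinity as $p\to p_c$. Proposition~\ref{prop:stab} applies at scale $m$, and Proposition~\ref{prop:leave} applies at scale $m+1$. In particular, by \eqref{eq:qm},
\begin{equation}\label{eq:m}
|p-p_c|\,w(m)\asymp1 .
\end{equation}

\subsection{Renormalisation above $p_c$}

\begin{lem}\label{lem:unique}
For every $\eps'>0$ there exists an integer $M$, independent of $p$, such that for $p>p_c$ close to $p_c$ and $r=Mm$,
\[
\pi_1(p;r,6r)\ge1-\eps'\qquad\text{and}\qquad\pi_4(p;2r,4r)\le\eps' .
\]
\end{lem}

\begin{proof}
\textbf{Merging two clusters.} Call $\La_{s'}\setminus\La_s$ \emph{favourable} if $\PP_p[\Circ(s,s')]\ge\kappa$. Since $p>p_c$, this holds whenever $s'\ge2s$. Consider a product measure with parameter $p$ in an annulus that contains $i$ disjoint concentric favourable annuli. If $X$ and $X'$ lie on the same side of it, then
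\begin{equation}\label{eq:merge}
\mu[\text{$X$ and $X'$ both reach the other side, and }X\nlr X']\le(1-c)^i .
\end{equation}
Indeed, reveal the favourable annuli one by one, starting from the side of $X$ and $X'$, and at each stage delete the edges beyond the current annulus. Let $u$ be the conditional probability that both sets reach across it without being connected. By Lemma~\ref{lem:glue}, they are connected with conditional probability at least $cu$. Hence $u\le1/(1+c)$.

Let $s\ge m$. Every crossing of $\Ann(s,s+6m)$ joins $\La_m(z)$ to $\partial\La_{5m}(z)$ for one of $Cs/m$ blocks. By $m$-regularity and BK, the number of crossing clusters has second moment at most $C(s/m)^2$. Condition on this annulus and apply \eqref{eq:merge} to each pair of crossing clusters. If $\La_{s'}\setminus\La_{s+6m}$ contains $i$ disjoint favourable annuli, we obtain
\begin{equation}\label{eq:merge2}
\pi_4(p;s,s')\le C(s/m)^2(1-c)^i .
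\end{equation}

\medskip\noindent
\textbf{Connecting seeds.} We build a supercritical lattice of seeds, in the spirit of \cite{DST16}. Let $\eps_1$ be a small absolute constant. Choose $\delta>0$ so that \eqref{eq:merge} is at most $\eps_1$ for $\Ann(\delta N,N/2)$, for all large $N$. The set $\partial\La_N$ is covered by $J=J(\delta)$ boxes of radius $\delta N$ centred on it.

By \eqref{eq:merge2}, for each $n\ge m$ there is $N(n)\ge10n$ with $\pi_4(p;n,N(n)/2)\le\eps_1$ and with $N(n)/m$ bounded in terms of $n/m$. Set $n_0=10m$ and $n_{a+1}=N(n_a)+1$. By independence and Proposition~\ref{prop:leave}(i),
\[
\prod_{a\ge0}\pi_1(p;n_a,N(n_a))\ge c .
\]
So for some $a\le C$, the scales $n=n_a$ and $N=N(n)\le Cm$ satisfy $\pi_1(p;n,N)\ge1-\eps_1^J$. By FKG (the square-root trick), there is $y\in\Z^2$ with $|y|=N$ such that
\[
\PP_p[\La_n\lr\La_{\delta N}(y)\text{ in }\La_N]\ge1-\eps_1 .
\]
Reflecting through $y$ and applying \eqref{eq:merge} around $y$, we get
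\[
\PP_p[\La_n\lr\La_n(2y)\text{ in }\La_{3N}]\ge1-3\eps_1 .
\]

Consider the square lattice generated by $2y$ and its rotation by $\pi/2$. Call its edge $xx'$ \emph{good} if $\La_n(x)\lr\La_n(x')$ in $\La_{3N}(x)\cup\La_{3N}(x')$, and $A_4(n,N/2)$ fails around both $x$ and $x'$. Each edge is good with probability at least $1-5\eps_1$, and the range of dependence is an absolute constant. The open paths of two adjacent good edges are connected within distance $N/2$ of their common vertex. Good paths and surrounding good circuits thus yield open ones within distance $3N$.

\medskip\noindent
\textbf{Conclusion.} If $\eps_1$ is small, Peierls' argument shows that $\pi_1(p;r,6r)\to1$ as $r/N\to\infty$. It also shows that, for $r/N$ large, every annulus of width $\sqrt{rN}$ in $\Ann(3r,4r)$ is favourable. Then \eqref{eq:merge2} gives
\[
\pi_4(p;2r,4r)\le C(r/m)^2e^{-c\sqrt{r/N}}.
\]
Since $m\le N\le Cm$, the lemma follows.
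\end{proof}

\begin{prop}\label{prop:decay}
On both sides of $p_c$, for $s\ge m$ and $|x|\ge3m$,
\[
\PP_p[0\lr\partial\La_s,\ 0\nlr\infty]\le C\pi_1(m)e^{-cs/m},\qquad
\PP_p[0\lr x,\ 0\nlr\infty]\le C\pi_1(m)^2e^{-c|x|/m}.
\]
\end{prop}

\begin{proof}
By independence,
\begin{equation}\label{eq:indep}
\pi_1(p;s)\le\pi_1(p;m-1)\,\pi_1(p;m,s),\qquad\PP_p[0\lr x]\le C\pi_1(p;|x|/3)^2 .
\end{equation}
For $p<p_c$, the result now follows from Propositions~\ref{prop:stab} and~\ref{prop:leave}(ii).

For $p>p_c$, take $r$ from Lemma~\ref{lem:unique}, with $\eps'$ a small absolute constant. By \eqref{eq:indep}, we may assume that $s,|x|\ge20r$. Call $z\in r\Z^2$ \emph{good} if $A_1(r,6r)$ occurs around $z$ and $A_4(2r,4r)$ does not. Then $z+\Ann(2r,4r)$ has a unique crossing cluster. For neighbouring good sites these clusters are connected, because the arm of either site crosses both annuli. So if $z$ lies in an infinite good component, its crossing cluster is connected to infinity.

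Suppose that $\Cl(0)$ is finite and reaches $\partial\La_s$. It crosses $z+\Ann(2r,4r)$ whenever it meets $\La_r(z)$. These sites $z$ form a connected set which contains $0$, has diameter at least $s/2$, and avoids all infinite good components. By Peierls' argument, such a set exists with probability at most $Ce^{-cs/r}$.

This bound persists if the boundedly many sites within distance $10r$ of $0$ or $x$ are declared bad. The existence of such a set is then independent of the arms from $0$ and from $x$ to distance $m$. Both inequalities follow, the second by taking $s=|x|$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{The correlation length.} Since $p$ is $m$-regular, \eqref{eq:fixed} and Lemma~\ref{lem:tube}(ii) provide $\eps_0>0$ such that $\pi_1(p;n,2n)\in[\eps_0,1-\eps_0]$ for all $n\le m$. Thus $L>m$ for $\eps\le\eps_0$. Conversely, $L\le C(\eps)m$. For $p>p_c$, this follows from Lemma~\ref{lem:unique}. For $p<p_c$, cover $\partial\La_n$ by blocks and use Proposition~\ref{prop:leave}(ii) to get $\pi_1(p;n,2n)\le C(n/m)e^{-cn/m}$.

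So $L\asymp m$, and $\pi_j(L)\asymp\pi_j(m)$ by \eqref{eq:qm}. Now \eqref{eq:L} follows from \eqref{eq:m}. Since $m$ depends only on $|p-p_c|$, we also have $L_\eps(p_c-t)\asymp L_\eps(p_c+t)$. Proposition~\ref{prop:stab} gives \eqref{eq:stab} for $n\le m$, and \eqref{eq:fixed} and \eqref{eq:extend} extend it to $n\le L$.

\medskip\noindent
\textbf{The density.} Let $p>p_c$. We have $\theta(p)\le\pi_1(p;m)\le C\pi_1(m)$. For the converse, apply Lemma~\ref{lem:glue} and FKG in $\La_{20m}\setminus\La_{10m}$ to the sources $\{0\}$ and $\partial\La_N$, and let $N\to\infty$. This gives
\[
\theta(p)\ge c\,\pi_1(p;20m)\,\PP_p[\La_{10m}\lr\infty]\ge c'\pi_1(m),
\]
which proves \eqref{eq:theta}.

\medskip\noindent
\textbf{The mean cluster size.} By \eqref{eq:indep}, \eqref{eq:qm} and Lemma~\ref{lem:tube}(i),
\[
\PP_p[0\lr x]\le C\pi_1(m)^2\frac m{1+|x|}\qquad\text{for }|x|\le3m .
\]
Summing this bound and that of Proposition~\ref{prop:decay} gives $\chi(p)\le Cm^2\pi_1(m)^2$. Conversely, for $x\in\La_m$, Lemma~\ref{lem:glue} and FKG give $\PP_p[0\lr x\text{ in }\La_{5m}]\ge c\pi_1(m)^2$. Independently, by Lemma~\ref{lem:tube}(ii), the remaining edges disconnect $\La_{5m}$ from infinity with probability at least $c$. This proves \eqref{eq:chi}.

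\medskip\noindent
\textbf{The radius of finite clusters.} The upper bound in \eqref{eq:xi} is in Proposition~\ref{prop:decay}. For the lower bound, let $\ell=m/100$, and let $T$ be the union of boxes in Lemma~\ref{lem:tube}(iii) along the segment from $0$ to $(2n,0)$. That lemma, together with Lemma~\ref{lem:glue} in $\La_{5\ell}\setminus\La_\ell$, connects $0$ to $\partial\La_n$ in $T$ with probability at least $c\pi_1(m)e^{-Cn/m}$. Independently, by Lemma~\ref{lem:tube}(ii), the remaining edges disconnect $T$ from infinity with probability at least $e^{-Cn/m}$.
\end{proof}

\end{document}
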